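\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremX}{Theorem}
\renewcommand{\thetheoremX}{\Alph{theoremX}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\pH}{{}^{\mathrm{p}}\!H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ad}{\operatorname{ad}}

\title{Quasirandom Groups and Algebraic Expanders}
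\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group and let $K=(\log|G|)^C$, where $C$ is a large absolute constant.
Suppose that $G$ has no nontrivial irreducible representation of degree at most $K$, in characteristic zero or in any prime characteristic up to $K$.
We show that $G$ has an expander Cayley graph whose degree and spectral gap depend only on the number of generators of $G$.
The proof rests on a Weil bound for noncommutative groups.
More generally, we prove that every regular algebraic graph over $\F_q$ whose neighbourhoods are irreducible curves is Ramanujan up to a constant factor.
\end{abstract}

\section{Introduction}

Following Gowers \cite{Gow08}, a finite group is said to be \emph{quasirandom} when it has no nontrivial complex representation of small degree.
Much of the interest in this condition comes from expander graphs.
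Sarnak and Xue \cite{SX91} used it to bound eigenvalues, and it is an essential ingredient in the method of Bourgain and Gamburd \cite{BG08,BGGT15}.
These arguments need every nontrivial degree to be at least $|G|^\varepsilon$.
Barbieri and Sabatini \cite{BS25} described the large groups with this property, and Sabatini \cite{Sab26} has since proved that boundedly many random elements of such a group give an expander.

Degrees as large as $|G|^\varepsilon$ are a severe demand.
They force the simple quotients to have bounded rank, and the solvable radical to be no larger than a power of its index.
It is observed in \cite{BS25} that part of the structure theory survives when the degrees are merely logarithmic in $|G|$.
This suggests a question: \emph{how much quasirandomness does expansion need?}
We show that a power of $\log|G|$ is enough, provided that small characteristics are also taken into account.

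As in \cite{BS25}, let $\D_r(G)$ be the least degree of a nontrivial irreducible representation of $G$ over an algebraically closed field of characteristic $r$.
Let $d(G)$ be the minimal number of generators of $G$.

\begin{definition}
A finite group $G$ is \emph{strongly $K$-quasirandom} if $\D_r(G)>K$ for $r=0$ and for every prime $r\leq K$.
\end{definition}

\begin{theoremX}\label{thm:A}
There are absolute constants $C,c>0$ with the following property.
If $G\neq1$ is strongly $(\log_2|G|)^C$-quasirandom, then $G$ has a generating multiset of size at most $C\,d(G)$ with spectral gap at least $c/d(G)$.
\end{theoremX}

So, when $d(G)$ is bounded, these groups are expanders of bounded degree.
The polylogarithmic regime is the correct one, because the statement fails for every exponent smaller than $\frac12$ (Section \ref{sec3}).
The proof applies, for instance, to every perfect group with a normal $p$-subgroup of order at most $\exp(p^{c'})$ and quotient $\SL_m(p)$, where $m\leq p^{c'}$ and $c'>0$ is absolute.
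The extension need not split.
Simple groups of unbounded rank were treated in \cite{KLN06}, while the expansion theorems for groups with a radical in \cite{SGV12,LV16,Sab26} have constants depending on a dimension or on $\varepsilon$.

Theorem \ref{thm:A} has two limitations, and for this reason it does not contain the theorem of \cite{Sab26}.
The generators are chosen rather than random, and simple quotients of small characteristic, such as $\SL_2(2^f)$, are excluded.
We do not know whether the hypothesis on $\D_0(G)$ alone suffices.

The second main result, on which the first depends, concerns all graphs defined by polynomials.

\begin{definition}
Let $X$ be a smooth, geometrically connected variety of dimension $e\geq1$ over $\F_q$.
An \emph{algebraic graph with fibre $X$} is a pair of morphisms $f_1,f_2\colon E\to V$ of affine varieties over $\F_q$, each of which is isomorphic over $V$ to the projection $V\times X\to V$.
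Its \emph{adjacency matrix} is indexed by $V(\F_q)$, and counts the points of $E(\F_q)$ with prescribed images under $f_1$ and $f_2$.
\end{definition}

All row and column sums of this matrix equal $|X(\F_q)|$.
The basic example is the Cayley graph of a linear algebraic group $V$ with respect to a subvariety $X$, where $f_1(g,x)=g$ and $f_2(g,x)=gx$.

\begin{theoremX}\label{thm:B}
Consider an algebraic graph with fibre $X$ of dimension $e$.
Suppose that $V,E\subseteq\A^M$, that $E$ is defined by at most $M$ equations of degree at most $\delta$, and that $f_1,f_2$ are given by polynomials of degree at most $\delta$.
Then every singular value of the adjacency matrix is either equal to $|X(\F_q)|$, or at most
$$ (4\delta+9)^{3M}\, q^{\,e-1/2}. $$
\end{theoremX}

When $X$ is a curve, the degree is about $q$ and the nontrivial singular values are $O(\sqrt q)$.
This is the Ramanujan bound up to a constant factor, so the exponent is best possible.
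For example, the graphs $D(k,q)$ of Lazebnik and Ustimenko \cite{LU95} have nontrivial eigenvalues $O_k(\sqrt q)$ for every $k$.
Ustimenko conjectured the bound $2\sqrt q$, which has been verified for small $k$ (see \cite{GT24}).

For Cayley graphs we can make the constant polynomial in the dimension, and this is what Theorem \ref{thm:A} requires.

\begin{theoremX}\label{thm:C}
Let $\gamma\in\GL_N(\F_q[x_1,\dots,x_e])$ have entries of degree at most $\delta$, where $\delta\geq1$, and suppose that $\gamma(0)=1$.
If $\pi$ is a nontrivial irreducible unitary representation of the group $\langle\gamma(x):x\in\F_q^e\rangle$, then
$$ \Big\|\,\frac1{q^e}\sum_{x\in\F_q^e}\pi(\gamma(x))\,\Big\| \ \leq\ \frac{(17N^3\delta)^{e+1}}{\sqrt q}. $$
\end{theoremX}

For $2\times2$ unitriangular matrices this is Weil's bound for polynomial exponential sums, up to the constant.
For commutative groups, such bounds belong to the theory of Weil, Deligne and Katz \cite{Del80,Kat12}.
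Dense algebraic graphs are covered by Tao's regularity lemma \cite{Tao15}.
For a sparse noncommutative Cayley graph, the usual argument through the Lang--Weil estimate saves a power of $q$ whose exponent decays with the dimension of the group.

The idea behind Theorems \ref{thm:B} and \ref{thm:C} is a dichotomy.
The adjacency operator either gains a factor $\sqrt q$ on the trace function of a simple perverse sheaf, or this function is constant on connected components.
A similar dichotomy is familiar from Katz's work on convolution \cite{Kat12}.
We iterate it, and remove the uncontrolled constants by the classical device of working over all extensions of $\F_q$ at once.
No information on the representations of the group is needed.
Theorem \ref{thm:A} then follows by generating $G$ with a few conjugates of a congruence quotient of $\SL_2(\Z)$, in the spirit of \cite{KLN06}.
Only this last deduction uses the Classification of the Finite Simple Groups.

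Section \ref{sec2} collects facts on spectral gaps, weights, and groups without small representations.
Section \ref{sec3} gives the examples which limit Theorem \ref{thm:A}.
The main theorems are proved in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{Spectral gap}

The \emph{spectral gap} of a multiset $S$ in a finite group is the minimum of
$\frac1{2|S|}\sum_{s\in S}\|sv-v\|^2$
over all unit vectors $v$ in nontrivial irreducible unitary representations.
It equals $1-\lambda_2$ for the random walk on the undirected Cayley graph.
In a unitary representation, $\Pi_H$ denotes the orthogonal projection onto the vectors fixed by a subgroup $H$, and $\Pi_x=\Pi_{\langle x\rangle}$.

We use Selberg's theorem in the following form \cite[Ch.~4]{Lub94}.
Let $a=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.

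\begin{theorem}[Selberg]\label{thSelberg}
There is $\kappa>0$ such that, for every $m$ and every vector $v$ in a unitary representation of $H=\SL_2(\Z/m\Z)$,
$$ \|av-v\|^2+\|bv-v\|^2\geq\kappa\,\|v-\Pi_Hv\|^2. $$
\end{theorem}

The next lemma is a standard form of the angle criterion of Dymara and Januszkiewicz (see \cite{EJ10}).

\begin{lemma}\label{lemAngle}
Let $Y=\langle x_1,\dots,x_r\rangle$ be finite.
Suppose that, in some unitary representation, $\|\Pi_{x_i}\Pi_{x_j}-\Pi_{\langle x_i,x_j\rangle}\|\leq\frac1{2r}$ for all $i\neq j$.
Then every vector $v$ satisfies
$$ \sum_i\|v-\Pi_{x_i}v\|^2\geq\tfrac12\|v-\Pi_Yv\|^2. $$
\end{lemma}
\begin{proof}
Put $Q_i=1-\Pi_{x_i}$ and $\Delta=\sum_iQ_i$.
Two orthogonal projections split the space into invariant lines and planes.
On an irreducible plane, $Q_i+Q_j$ has eigenvalues $1\pm\cos\theta$, where $\cos\theta\leq\frac1{2r}$.
Hence $(Q_i+Q_j)^2\geq(1-\frac1{2r})(Q_i+Q_j)$.
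Summing over $i<j$ gives $\Delta^2+(r-2)\Delta\geq(1-\frac1{2r})(r-1)\Delta$, and so $\Delta^2\geq\frac12\Delta$.
The kernel of $\Delta$ is the space of $Y$-fixed vectors.
\end{proof}

\subsection{Weights and zeta functions}

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.
All our $\ell$-adic complexes are bounded, constructible, mixed, and defined over $\F_q$.
A complex $\cF$ on a variety $Y$ has a \emph{trace function} $t_\cF$, which we regard as a sequence of functions on the sets $Y(\F_{q^k})$, $k\geq1$.
We have $t_\cF=\sum_i(-1)^it_{\pH^i(\cF)}$, where $\pH^i$ is perverse cohomology.
The functors $f^*$ and $Rf_!$ act on trace functions by pullback and by summation over fibres.
We need the following results of Deligne \cite{Del80} and of \cite{BBD}.

\begin{itemize}
\item[(P1)] Perverse sheaves have finite length, and having weights $\leq w$ passes to their subquotients.
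If a complex $\cF$ has weights $\leq w$, then $\pH^i(\cF)$ has weights $\leq w+i$ \cite[4.3.1, 5.3.1, 5.4.1]{BBD}.
\item[(P2)] If $\cF$ has weights $\leq w$, then so do $f^*\cF$ and $Rf_!\cF$, while $\cF[e]$ has weights $\leq w+e$ \cite[5.1.14]{BBD}.
\item[(P3)] Let $f$ be smooth and surjective, with geometrically connected fibres of dimension $e$.
Then $f^!=f^*(e)[2e]$, and $f^*[e]$ takes simple perverse sheaves to simple perverse sheaves.
If $\cF$ is perverse, then $\pH^i(Rf_!\cF)=0$ for $i>e$ \cite[4.2.4--4.2.6]{BBD}.
\end{itemize}

The stalks of a perverse sheaf have bounded dimension and lie in nonpositive degrees.
So, if $\cF$ is perverse with weights $\leq w$, then
\begin{equation}\label{eqPoint}
|t_\cF(y)|\leq C_\cF\,q^{kw/2}\qquad\text{for all }k\text{ and all }y\in Y(\F_{q^k}).
\end{equation}

By the rationality of the zeta function, $|Y(\F_{q^k})|=\sum_jc_j\alpha_j^k$ with distinct nonzero complex numbers $\alpha_j$ and nonzero integers $c_j$.
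We write $\beta(Y)=\sum_j|c_j|$ for the total degree of the zeta function.

\begin{theorem}[Bombieri \cite{Bom78}]\label{thBombieri}
If $Y\subseteq\A^n$ is defined by $r$ equations of degree at most $\delta$, then $\beta(Y)\leq(4\delta+9)^{n+r}$.
\end{theorem}

\subsection{Groups without small representations}

From now on, $C$ is a sufficiently large absolute constant and $n\geq5$.
We use Gr\"un's lemma freely: if $G$ is perfect, then $G/Z(G)$ has trivial centre.

\begin{definition}
Let $p>n^C$ be prime.
A nontrivial finite group $G$ is \emph{of type $(p,n)$} if it is perfect, $|G|\leq2^n$, and $G/O_p(G)$ is the quotient of $\Gamma=\bL(\F_p)$ by a central subgroup, where $\bL$ is a simply connected semisimple group over $\F_p$.
\end{definition}

Restrictions of scalars are allowed as factors of $\bL$.
By Steinberg's theorem \cite[Sec.~6.1]{GLS}, $\Gamma$ is the universal perfect central extension of $G/\Sol(G)$, and its centre has order prime to $p$.
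Comparing orders gives $\dim\bL\leq n$.
Nontrivial quotients of $G$ are again of type $(p,n)$.

The $p$-groups that we meet have class less than $p$, so Lazard's correspondence \cite[Ch.~10]{Khu98} turns them into Lie rings.
In such a group, the elements of order dividing $p$ form a subgroup, and $[x^{p^j},y]=1$ if and only if $[x,y^{p^j}]=1$.

The following lemma extends the argument of \cite[Theorem A]{BS25} to the solvable radical.

\begin{lemma}\label{lemStructure}
Let $G\neq1$ be strongly $n^C$-quasirandom, where $n=\log_2|G|$.
Then $G$ is a central product of normal subgroups $G_p$, for distinct primes $p$, where $G_p$ is of type $(p,n)$ and $d(G_p)\leq d(G)$.
\end{lemma}
\begin{proof}
The group $G$ is perfect, so $n>5$.
Put $K=n^C$.
Every action of $G$ on at most $K$ points is trivial.

A nonabelian chief factor is a product of at most $n$ simple groups, so it is a simple group $T$.
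By Schreier's conjecture, $G/C_G(T)\cong T$.
It follows that $G/\Sol(G)$ is a direct product of such groups.
Since $C$ is large, $T$ is neither sporadic nor alternating.
A group of Lie type has a nontrivial representation of degree $O(\log|T|)$ in its defining characteristic, so this characteristic exceeds $K$.

Next let $M$ be a noncentral abelian chief factor, of characteristic $r$, and put $H=G/C_G(M)$.
Then $H$ has a faithful irreducible module $W$ over $\overline\F_r$, of dimension at most $n$.
An abelian normal subgroup of $H$ has at most $n$ homogeneous components on $W$, hence only one, and so it acts by scalars.

Suppose that $N/Z(H)$ is an abelian minimal normal subgroup of $H/Z(H)$.
Then $Z(N)=Z(H)$.
Elements in distinct cosets of $Z(N)$ are eigenvectors for the conjugation action of $N$ on $\mathrm{End}(W)$, with distinct characters.
Hence $|N/Z(H)|\leq n^2$, and $H$ acts trivially on $N/Z(H)$, against Gr\"un's lemma.
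So $\Sol(H)=Z(H)$.
A simple group of Lie type in characteristic $p$ has no nontrivial projective representation of degree less than $(p-1)/2$ in any other characteristic \cite{LS74}.
Thus all the simple factors of $H/Z(H)$ have characteristic $r$.

The Fitting subgroup $F$ is the intersection of the centralizers of the chief factors, so we have shown that $[\Sol(G),G]\leq F$.
Let $G_p$ be the perfect core of the preimage of the product of the factors of $G/\Sol(G)$ of characteristic $p$.
These normal subgroups generate $G$.
For $r\neq p$, the group $G_p$ centralizes every chief factor inside $O_r(G)$.
Being perfect, it centralizes $O_r(G)$.
Hence the solvable radical of $G_p/O_p(G_p)$ lies in the second centre, and so in the centre.
Therefore $G_p$, when nontrivial, is of type $(p,n)$.

For $r\neq p$, the group $G_r$ centralizes $O_p(G_p)$ and $G_p/\Sol(G_p)$.
So it also centralizes the perfect central extension $G_p/O_p(G_p)$.
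It therefore induces an abelian group of automorphisms of $G_p$, and $[G_p,G_r]=1$.
Finally, a central quotient of the perfect group $G_p$ is a quotient of $G$, which gives $d(G_p)\leq d(G)$.
\end{proof}

\subsection{Lifting subgroups and generators}

In this subsection $G$ is of type $(p,n)$, and $P=O_p(G)$.
The chief factors of $G$ inside $P$ are $\F_p\Gamma$-modules of dimension at most $n$.
We call a $p$-element of $G$ \emph{regular} if its image in $G/P$ comes from a regular unipotent element of $\Gamma$.

\begin{lemma}\label{lemSL2}
There is a continuous homomorphism $\phi\colon\SL_2(\Z_p)\to G$ such that $u=\phi(a)$ is regular and $u^p\in P$.
\end{lemma}
\begin{proof}
Since $p$ exceeds the Coxeter numbers of $\bL$, there is a principal homomorphism $\SL_2\to\bL$ over $\F_p$, which takes $a$ to a regular unipotent element \cite{McN05}.
This gives a map from $\Lambda=\SL_2(\Z_p)$ to $G/P$.
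To lift it along a chief series, it suffices to show that $H^2(\Lambda,M)=0$ for every $\F_p\Lambda$-module $M$ of dimension at most $n$.

The group $\Lambda$ is perfect, $p$-adic analytic of dimension $3$, and has no $p$-torsion.
By Poincar\'e duality \cite[Theorem 5.1.9]{SW00}, $H^2(\Lambda,M)$ is dual to $H^1(\Lambda,M^*)$.
A class in the latter group gives an extension of $\F_p$ by $M^*$, of dimension at most $n+1\leq p-2$.
The element $a$ acts unipotently on this module, so $a^p$ acts trivially.
The closed normal subgroup generated by $a^p$ is the first congruence subgroup, so the action factors through $\SL_2(p)$.
By Guralnick's theorem \cite{Gur99}, a faithful module of dimension at most $p-2$ for a finite group with no nontrivial normal $p$-subgroup is completely reducible.
Hence the class is zero.
\end{proof}

\begin{lemma}\label{lemGen}
There is an absolute constant $k$ such that, if $u\in G$ is regular and $r>k\,d(G)$, then $G$ is generated by $r$ conjugates of $u$.
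\end{lemma}
\begin{proof}
In each simple factor $T$ of $G/\Sol(G)$, the class of $u$ has size at least $|T|^{1/2}$.
By Liebeck and Shalev \cite{LS01}, a fixed power of this class is all of $T$.
There are at most $n\leq|T|^{1/2}$ factors, so $G/\Sol(G)$ is $2$-generated \cite{MT13}.
Thus $G/\Sol(G)$, and hence its perfect central extension $G/P$, is generated by a bounded number $k$ of conjugates of $u$.

We now descend a chief series of $P$ by Gasch\"utz's counting argument.
By induction, assume that $M\leq P$ is a minimal normal subgroup, and that conjugates $u_1,\dots,u_r$ of $u$ generate $G$ modulo $M$.
If $M$ is central, then they generate $G$, because $G$ is perfect.
Otherwise $M$ is the sum of $k$ conjugates of $[M,u]$, so $|[M,u]|\geq|M|^{1/k}$.
There are then at least $|M|^{r/k}$ tuples $(u_1^{m_1},\dots,u_r^{m_r})$ with $m_i\in M$.
Each of them generates either $G$ or a complement to $M$.
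A complement contains at most one such tuple, and there are at most $|M|^{d(G)}$ complements.
So some tuple generates $G$.
\end{proof}

\begin{lemma}\label{lemLevi}
Suppose that $G$ has a regular element $u$ of order $p$.
Then $P$ has exponent dividing $p$, and $G=P\rtimes L$, where $L$ is a quotient of $\Gamma$.
\end{lemma}
\begin{proof}
Let $\mathbf T\mathbf U$ be the Borel subgroup of $\bL$ containing the regular unipotent element which corresponds to $u$, with $\mathbf T$ defined over $\F_p$.
Put $T=\mathbf T(\F_p)$ and $U=\mathbf U(\F_p)$.
Frobenius acts on the weight lattice as $p\tau$, where $\tau$ permutes the fundamental weights.
A weight is trivial on $T$ exactly when it lies in the image of $p\tau-1$.
Consequently,
\begin{equation}\label{eqWeight}
\text{if }\mu\neq0\text{ and }|\langle\mu,\alpha^\vee\rangle|<p-1\text{ for all simple roots }\alpha,\text{ then }\mu|_T\neq1.
\end{equation}

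We first show that a Sylow $p$-subgroup $Q$ of $G$ has exponent $p$.
The group $G/[P,G]$ is a perfect central extension of $G/\Sol(G)$, so $P=[P,G]$.
Thus $P$ is generated by the commutators $[x,u']$, where $x\in P$ and $u'$ is conjugate to $u$.
Each of these is a product of two elements of order $p$ in the $p$-group $P\langle u'\rangle$.
So $P$ has exponent dividing $p$.
By \eqref{eqWeight}, the simple roots are distinct characters of $T$.
Hence the $T$-conjugates of a regular element of $U$ generate $U$ modulo its Frattini subgroup.
It follows that $Q$ is generated by elements of order $p$, and so it has exponent $p$.

We lift the map $\Gamma\to G/P$ along a chief series of $P$.
At each step we have to split an extension of an irreducible module $M$ by $\Gamma$, where $\dim M\leq n$ and the Sylow $p$-subgroups have exponent $p$.
By Gasch\"utz's theorem, it suffices to split it over $U$.
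The exponential identifies $\mathbf U$ with $\Lie(\mathbf U)$, endowed with the Campbell--Hausdorff product \cite[Sec.~5]{Sei00}.
So Lazard's correspondence turns the extension over $U$ into an extension of Lie algebras over $\F_p$.
Its class lies in $H^2(\mathfrak u,M)^T$, where $\mathfrak u=\Lie(\mathbf U)(\F_p)$, and we show that this space is zero.

Over $\overline\F_p$, the module $M$ is a sum of irreducible $\bL$-modules $L(\lambda)$ with $\lambda$ restricted \cite[Sec.~2.8]{GLS}.
For a simple root $\alpha$, the $\alpha$-string through $\lambda$ shows that $\langle\lambda,\alpha^\vee\rangle<\dim L(\lambda)\leq n$.
Hence $|\langle\lambda+\rho,\alpha^\vee\rangle|\leq n^2$ for every root $\alpha$, where $\rho$ is half the sum of the positive roots.
In particular, root subgroups act on $L(\lambda)$ by exponentials.
So the action of $\mathfrak u$ given by Lazard's correspondence is the usual one.

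Since $\lambda$ lies in the lowest alcove, Kostant's theorem holds in characteristic $p$ \cite{UGA09}.
It says that the weights of $H^2(\Lie(\mathbf U),L(\lambda))$ are the weights $w(\lambda+\rho)-\rho$, for the elements $w$ of length $2$ in the Weyl group.
These are nonzero, and their coordinates are at most $n^2+1$ in absolute value.
By \eqref{eqWeight}, none of them is trivial on $T$.

Thus $\Gamma\to G/P$ lifts to $G$.
Its image $L$ meets $P$ trivially, because $O_p(L)=1$.
\end{proof}

\section{Nonexpanding groups of affine type}\label{sec3}

The following example shows that the exponent $C$ in Theorem \ref{thm:A} cannot be smaller than $\frac12$.
The obstruction is the one found by Lubotzky and Weiss \cite{LW93}.

\begin{example}
Let $p$ be a large prime, and choose a prime $\ell$ between $p^p$ and $2p^p$.
The group $L=\PSL_2(p)$ acts on the projective line $\Omega$.
Let $W\leq\F_\ell^{\,\Omega}$ be the irreducible module of vectors with zero sum, and put $G=W\rtimes L$.
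Then $\log|G|=O(p^2\log p)$.
There are $|W|$ complements to $W$, so some lift of a generating pair of $L$ generates $G$, and $d(G)=2$.

Consider a nontrivial irreducible representation of $G$ in characteristic $0$ or $r<p$.
If it is trivial on $W$, then its degree is at least $(p-1)/2$.
Otherwise, by Clifford's theorem, its degree is at least the length of a nontrivial orbit of $L$, which is at least $p$.
So $G$ is strongly $(\log_2|G|)^{1/2-o(1)}$-quasirandom.

For $j\in\F_\ell^*$, let $G$ act on $\mathbb C^\Omega$, with $L$ permuting the coordinates and $w\in W$ acting diagonally by the scalars $\exp(2\pi i\,jw_\omega/\ell)$.
This representation has no nonzero fixed vector.
Fix $k$, and take any $k$ elements of $G$.
Their components in $W$ have $k(p+1)$ coordinates in all.
By Dirichlet's theorem we can choose $j$ so that all the corresponding scalars are $1+O(p^{-1/(2k)})$.
The constant vector is then almost invariant, and the spectral gap tends to zero as $p\to\infty$.
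\end{example}

\section{Proof of the main theorems}\label{sec4}

\subsection{Proof of Theorems \ref{thm:B} and \ref{thm:C}}

Fix an algebraic graph $f_1,f_2\colon E\to V$ with fibre $X$ of dimension $e$.
Let $Z_m\subseteq E^{2m}$ be the variety of closed walks of length $2m$, defined by
$$ f_2(y_{2i-1})=f_2(y_{2i}),\qquad f_1(y_{2i})=f_1(y_{2i+1})\qquad(1\leq i\leq m), $$
where $y_{2m+1}=y_1$.
Both theorems follow from the next statement.

\begin{proposition}\label{propMain}
Every singular value $s\neq|X(\F_q)|$ of the adjacency matrix satisfies
$$ s\ \leq\ q^{\,e-1/2}\,\limsup_{m\to\infty}\beta(Z_m)^{1/(2m)}. $$
\end{proposition}

We work over all the fields $\F_{q^k}$ simultaneously.
Put $d_k=|X(\F_{q^k})|$, and let $A_k$ be the adjacency operator over $\F_{q^k}$, that is, pullback along $f_1$ followed by summation over the fibres of $f_2$.
Its adjoint $A_k^*$ is obtained by exchanging $f_1$ and $f_2$.
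We let these operators act on the second variable of a function on $(V\times V)(\F_{q^k})$.
Accordingly, we put $g_i=\mathrm{id}\times f_i\colon V\times E\to V\times V$, and note that (P3) applies to $g_1$ and $g_2$.

Consider sequences $\varphi=(\varphi_k)_{k\geq1}$ of such functions, on which $A=(A_k)$ and $A^*=(A_k^*)$ act termwise.
Let $\cW_w$ be the additive group generated by the trace functions of the perverse sheaves on $V\times V$ with weights $\leq w$.
Let
$$ \cI=\{\varphi:A_k^*A_k\varphi_k=d_k^2\varphi_k\text{ for all }k\},\qquad
\cI'=\{\varphi:A_kA_k^*\varphi_k=d_k^2\varphi_k\text{ for all }k\}. $$
Clearly $A\cI\subseteq\cI'$ and $A^*\cI'\subseteq\cI$.

\begin{lemma}\label{lemKey}
We have $A\cW_w\subseteq\cW_{w+2e-1}+\cI'$ and $A^*\cW_w\subseteq\cW_{w+2e-1}+\cI$.
\end{lemma}
\begin{proof}
By symmetry it is enough to prove the first inclusion.
By (P1), we may consider the trace function $\varphi$ of a simple perverse sheaf $\cF$ with weights $\leq w$.
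Put
$$ \cG=Rg_{2!}\big(g_1^*\cF[e]\big). $$
Then $t_\cG=(-1)^eA\varphi$.
By (P2), $\cG$ has weights $\leq w+e$, and by (P3) we have $\pH^i(\cG)=0$ for $i>e$.

Suppose first that $\pH^e(\cG)=0$.
By (P1), all the perverse cohomology sheaves of $\cG$ have weights $\leq w+2e-1$.
Thus $A\varphi\in\cW_{w+2e-1}$.

Otherwise, let $\cF'$ be a simple quotient of $\pH^e(\cG)$.
Since $e$ is the top perverse degree, there is a nonzero morphism $\cG\to\cF'[-e]$.
By adjunction we obtain a nonzero morphism
$$ g_1^*\cF[e]\ \longrightarrow\ g_2^!\cF'[-e]=g_2^*\cF'(e)[e]. $$
Both sides are simple perverse sheaves by (P3), so this is an isomorphism over $\F_q$.
If $\psi$ is the trace function of $\cF'(e)$, then $\varphi_k\circ g_1=\psi_k\circ g_2$ for every $k$.
Summing over the fibres of $g_2$ and of $g_1$ gives $A_k\varphi_k=d_k\psi_k$ and $A_k^*\psi_k=d_k\varphi_k$.
Hence $A\varphi\in\cI'$.
\end{proof}

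\begin{proof}[Proof of Proposition \ref{propMain}]
Regard $A_k$ as a matrix indexed by $V(\F_{q^k})$, and put
$$ \Theta_m(k)=\operatorname{tr}\big((d_k^2-A_k^*A_k)(A_k^*A_k)^m\big)=\sum_s(d_k^2-s^2)s^{2m}, $$
where $s$ runs over its singular values.
All the terms are nonnegative, because $s\leq d_k$.

Let $D=\dim V$, and let $\mathbf 1_\Delta$ be the indicator function of the diagonal of $V\times V$.
The constant sheaf on the diagonal has weights $\leq0$ and lies in perverse degrees $\leq D$, so $\mathbf 1_\Delta\in\cW_D$.
Applying Lemma \ref{lemKey} $2m$ times, we write
$$ (A^*A)^m\mathbf 1_\Delta=\varphi+\psi,\qquad\varphi\in\cW_{D+2m(2e-1)},\quad\psi\in\cI. $$
The operator $d_k^2-A_k^*A_k$ annihilates $\psi_k$, and has norm at most $2d_k^2$ for the supremum norm.
The number $\Theta_m(k)$ is the sum of $(d_k^2-A_k^*A_k)\varphi_k$ over the diagonal.
So \eqref{eqPoint} gives
\begin{equation}\label{eqAsymp}
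\Theta_m(k)\leq C_m\,R_m^{\,k},\qquad\text{where }R_m=q^{\,3D/2+2e+m(2e-1)}
\end{equation}
and $C_m$ does not depend on $k$.

We have no control over $C_m$.
However, the trace of $(A_k^*A_k)^m$ counts closed walks, and so
$$ \Theta_m(k)=|X(\F_{q^k})|^2\,|Z_m(\F_{q^k})|-|Z_{m+1}(\F_{q^k})|=\sum_jc_j\alpha_j^k. $$
Here the $\alpha_j$ are distinct and nonzero, the $c_j$ are nonzero integers, and
$\sum_j|c_j|\leq\beta(X)^2\beta(Z_m)+\beta(Z_{m+1})$.
The rational function $\sum_{k\geq1}\Theta_m(k)z^k$ has a pole at each $1/\alpha_j$.
By \eqref{eqAsymp}, the series converges for $|z|<1/R_m$, so $|\alpha_j|\leq R_m$ for every $j$.
Taking $k=1$, each singular value $s$ of $A_1$ satisfies
$$ (d_1^2-s^2)s^{2m}\leq\Theta_m(1)\leq\big(\beta(X)^2\beta(Z_m)+\beta(Z_{m+1})\big)R_m. $$
If $s\neq d_1$, we take $2m$-th roots and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The variety $Z_m\subseteq\A^{2mM}$ is defined by at most $4mM$ equations of degree at most $\delta$.
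Theorem \ref{thBombieri} gives $\beta(Z_m)\leq(4\delta+9)^{6mM}$, and we apply Proposition \ref{propMain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take $V=\GL_N$, $X=\A^e$ and $E=V\times X$, with $f_1(g,x)=g$ and $f_2(g,x)=g\gamma(x)$.
Then $Z_m\cong\GL_N\times Y_m$, where $Y_m\subseteq\A^{2me}$ is defined by
$$ \gamma(y_1)\gamma(y_2)^{-1}\cdots\gamma(y_{2m-1})\gamma(y_{2m})^{-1}=1. $$
The determinant of $\gamma$ is constant, so each pair $\gamma(y)\gamma(y')^{-1}$ has entries of degree at most $N\delta$.

Divide the $m$ pairs into $J=\lceil m/N^2\rceil$ consecutive blocks of at most $N^2$ pairs, with products $B_1,\dots,B_J$.
Introduce matrix variables $W_1,\dots,W_{J-1}$, and put $W_0=W_J=1$.
Then $Y_m$ is isomorphic to the variety defined by $W_j=W_{j-1}B_j$ for $1\leq j\leq J$.
This system has at most $2me+m$ variables and at most $m+N^2$ equations, of degree at most $N^3\delta+1$.
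By Theorem \ref{thBombieri},
$$ \limsup_{m\to\infty}\beta(Z_m)^{1/(2m)}\leq(4N^3\delta+13)^{e+1}\leq(17N^3\delta)^{e+1}. $$

The operator $A_1^*$ is $\sum_x\gamma(x)$, acting in the right regular representation of $\GL_N(q)$.
The restriction of this representation to $\langle\gamma(x):x\in\F_q^e\rangle$ contains $\pi$.
So $\|\sum_x\pi(\gamma(x))\|$ is a singular value of $A_1$.
If it were equal to $q^e$, then for some unit vector $v$ all the vectors $\pi(\gamma(x))v$ would coincide with $\pi(\gamma(0))v=v$.
This is impossible, as $\pi$ is irreducible and nontrivial.
The result follows from Proposition \ref{propMain}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

We begin with linear groups.

\begin{lemma}\label{lemLinear}
Let $Y\leq\GL_N(p)$ be generated by $p$-elements $x_1,\dots,x_r$, and suppose that $\sqrt p\geq2r(34N^4)^3$.
Then every vector $v$ in a unitary representation of $Y$ satisfies
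$$ \sum_i\|v-\Pi_{x_i}v\|^2\geq\tfrac12\|v-\Pi_Yv\|^2. $$
\end{lemma}
\begin{proof}
Since $p>N$, we have $x_i^p=1$, and $x_i^t=\sum_{j<N}\binom tj(x_i-1)^j$ is a polynomial in $t$ over $\F_p$.
The average of $\gamma(s,t)=x_i^sx_j^t$ over $\F_p^2$ acts as $\Pi_{x_i}\Pi_{x_j}$.
Theorem \ref{thm:C}, with $e=2$ and $\delta=2N$, gives
$$ \|\Pi_{x_i}\Pi_{x_j}-\Pi_{\langle x_i,x_j\rangle}\|\leq(34N^4)^3/\sqrt p. $$
Now apply Lemma \ref{lemAngle}.
\end{proof}

A group of type $(p,n)$ may have no faithful representation of small degree in characteristic $p$, as $\SL_2(\Z/p^2\Z)$ shows.
Nevertheless, each of its irreducible complex representations can be handled by a single application of Lemma \ref{lemLinear}.

\begin{proposition}\label{propType}
Let $G$ be of type $(p,n)$, and let $u$ be a regular element with $u^p\in O_p(G)$.
Suppose that $G$ is generated by conjugates $u_1,\dots,u_r$ of $u$, where $r\leq kn+1$ and $k$ is as in Lemma \ref{lemGen}.
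If $v$ is a unit vector in a unitary representation of $G$ without nonzero fixed vectors, then
$$ \eta:=\sum_i\|v-\Pi_{u_i}v\|^2\ \geq\ \frac1{25}. $$
\end{proposition}
\begin{proof}
We may assume that the representation $\pi$ is irreducible and, passing to a quotient, faithful.
Put $P=O_p(G)$.
Since $p>n^C$, Lemma \ref{lemLinear} applies to the image of $G$ in any group $\GL_N(p)$ with $N\leq n^2+2n$.
We distinguish two cases.

\medskip\noindent\textsc{Suppose that $u^p\neq1$.}
Choose $j\geq1$ such that $z=u_1^{p^j}$ has order $p$.
Every conjugate $z'$ of $z$ lies in $P$, and $(z')^{p^j}=1$.
Working in the $p$-group $P\langle u_1\rangle$, we deduce that $[u_1^{p^j},z']=1$.
So the normal closure $Z$ of $z$ is elementary abelian, and we regard it as an $\F_pG$-module of dimension at most $n$.
By Clifford's theorem, the characters of $Z$ which occur in $\pi$ correspond to one orbit $O\subseteq Z^*\setminus\{0\}$.

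Let $O_0=\{\chi\in O:\chi(z)=0\}$.
We claim that $|O_0|\leq|O|/2$.
A proper subspace of $Z$ which contains $z$ is moved by some $u_i$.
So we can choose $x_1,\dots,x_m$ among the $u_i$, with $m\leq n$, such that the vectors $x_m^{t_m}\cdots x_1^{t_1}z$ span $Z$ as $t$ runs over $\F_p^m$.
For each $\chi\in O$, the function $t\mapsto\chi(x_m^{t_m}\cdots x_1^{t_1}z)$ is a nonzero polynomial of degree at most $n^2$.
By the Schwartz--Zippel lemma, it vanishes with probability at most $n^2/p$.
Averaging over $\chi$ gives $|O_0|/|O|\leq n^2/p$, and the claim follows.

Decompose $v=\sum_{\chi\in O}v_\chi$ into eigenvectors of $Z$, and define a unit vector $w\in\ell^2(O)$ by $w(\chi)=\|v_\chi\|$.
The map $v\mapsto w$ is $G$-equivariant and does not increase distances.
Hence $\|w-\Pi_{u_i}w\|\leq\|v-\Pi_{u_i}v\|$.
The action of $G$ on $O$ factors through $\GL(Z^*)$, so Lemma \ref{lemLinear} gives a constant function $w_0$ with $\|w-w_0\|\leq\sqrt{2\eta}$.

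On the other hand, $\Pi_{u_1}v$ is fixed by $z$, so its components outside $O_0$ vanish.
Thus the restriction of $w$ to $O\setminus O_0$ has norm at most $\sqrt\eta$.
By the claim, $\|w_0\|\leq\sqrt2\,(\sqrt\eta+\sqrt{2\eta})$.
Therefore
$$ 1\leq\|w_0\|+\sqrt{2\eta}\leq(2+2\sqrt2)\sqrt\eta\leq5\sqrt\eta. $$

\medskip\noindent\textsc{Suppose that $u^p=1$.}
By Lemma \ref{lemLevi}, $G=P\rtimes L$, and $P$ corresponds to a nilpotent Lie algebra $\mathfrak p$ over $\F_p$ of dimension at most $n$.
Let $\mathfrak h=\mathfrak p\rtimes\mathrm{Der}(\mathfrak p)$.
The group $G$ acts on $\mathfrak h$, where $x\in P$ acts as $\exp(\ad x)$ and $L$ acts through $\mathrm{Aut}(\mathfrak p)$.
Adding the adjoint representation of $G/P$ on $\Lie(\bL)(\F_p)$, we obtain a homomorphism $G\to\GL_N(p)$ with $N\leq n^2+2n$.

We claim that its kernel is central.
Let $xl$ be in the kernel, with $x\in P$ and $l\in L$.
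Then $l\in Z(L)$, so $l$ has order prime to $p$.
Since $x$ acts unipotently, both $x$ and $l$ act trivially on $\mathfrak h$.
Hence $l\in Z(G)$, while $x$ is central in $P$ and is annihilated by every derivation of $\mathfrak p$.
As $p>2n$, each $p$-element of $L$ acts on $\mathfrak p$ as the exponential of a nilpotent derivation, and so it fixes $x$.
These elements generate $L$, and the claim follows.

We finish with Serre's argument for central extensions \cite[Sec.~1.7]{BHV08}.
The centre of $G$ acts trivially in $\pi\otimes\overline\pi$, so Lemma \ref{lemLinear} applies to $w=v\otimes\overline v$.
Comparing $w$ with the $u_i$-fixed vector $\Pi_{u_i}v\otimes\overline{\Pi_{u_i}v}$ gives $\|w-\Pi_{u_i}w\|\leq2\|v-\Pi_{u_i}v\|$.
Thus $\|w-\Pi_Gw\|^2\leq8\eta$.
By Schur's lemma, the left-hand side equals $1-1/\dim\pi$.
This is at least $\frac12$, because $G$ is perfect.
Hence $\eta\geq\frac1{16}$.
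\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $n=\log_2|G|$ and $r=k\,d(G)+1$, so that $r\leq kn+1$.
Write $G$ as the central product of the subgroups $G_p$ of Lemma \ref{lemStructure}.
For each $p$, Lemma \ref{lemSL2} gives $\phi_p\colon\SL_2(\Z_p)\to G_p$, and we put $u_p=\phi_p(a)$.
By Lemma \ref{lemGen}, there are $g_{p,1},\dots,g_{p,r}\in G_p$ such that the elements $u_p^{\,g_{p,i}}$ generate $G_p$.

The maps $\phi_p$ have commuting images, so their product defines a homomorphism $\phi\colon\SL_2(\Z)\to G$.
It factors through some $\SL_2(\Z/m\Z)$.
By the Chinese remainder theorem, its image $H$ contains the image of every $\phi_p$.
Put $g_i=\prod_pg_{p,i}$, and define
$$ S=\{\phi(a)^{g_i},\ \phi(b)^{g_i}\ :\ 1\leq i\leq r\}. $$

Let $v$ be a unit vector in a nontrivial irreducible unitary representation of $G$.
Some $G_p$ acts nontrivially and, being normal, has no nonzero fixed vector.
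The subgroup $H^{g_i}$ contains $u_{p,i}:=u_p^{\,g_{p,i}}$.
Theorem \ref{thSelberg} and Proposition \ref{propType} give
$$ \sum_{s\in S}\|sv-v\|^2\ \geq\ \kappa\sum_{i=1}^r\|v-\Pi_{H^{g_i}}v\|^2\ \geq\ \kappa\sum_{i=1}^r\|v-\Pi_{u_{p,i}}v\|^2\ \geq\ \frac\kappa{25}. $$
So $S$ has size $2r=O(d(G))$ and spectral gap at least $\kappa/(100r)$.
In particular, it generates $G$.
\end{proof}

\end{document}
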